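\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}

\title[Automorphisms of rigid flat Calabi-Yau manifolds]{On the automorphism groups of rigid flat Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

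\begin{abstract}
We show that every finite group is the full automorphism group of an infinitesimally rigid projective manifold with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. The manifolds are free quotients of abelian varieties by groups of odd order, and the given group is also the outer automorphism group of the fundamental group. In particular there are flat K\"ahler manifolds that admit no periodic homeomorphism other than the identity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Free quotients $X=T/G$ of a complex torus by a finite group are the flat members of the class of compact Ricci-flat K\"ahler manifolds. When the canonical bundle is trivial and $h^{1,0}=h^{2,0}=0$, we call $X$ a \emph{flat Calabi-Yau manifold}. In dimension three these are the Calabi-Yau threefolds of type A of \cite{OS}. From dimension four on, a torus quotient can be rigid \cite{BC,BG,DG}. It is then an isolated point of its moduli stack, and the only local invariant of the stack at that point is the group $\Aut(X)$. We determine which finite groups occur in this way.

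There is an older question about flat Riemannian manifolds. If $b_1(X)=0$, the group of affine self-maps of $X$ is $\Out(\pi_1X)$ \cite{CV}. This group is finite exactly when the rational holonomy representation is multiplicity free and its constituents remain irreducible over $\R$ \cite{Sz96}. Problems 5 and 6 of Szczepa\'nski's list \cite{Sz06} ask which holonomy groups allow $\Out(\pi_1X)$ to be finite, and which finite groups then arise as $\Out(\pi_1X)$. The first problem is studied in \cite{HS}, and the hyperbolic analogue of the second was solved in \cite{BL}. The published constructions closest to ours are these:
\begin{center}
\begin{tabular}{ccl}
Reference & $\Out$ & \\ \hline
\cite{Wa} & $1$ & A flat manifold of real dimension $141$, with holonomy $M_{11}$\\
\cite{Lu} & $\Z/3$ & A flat manifold with $b_1=0$\\
\cite{Lu} & $S_n$ & Powers of a flat manifold with no symmetries\\
\cite{LS} & $1$ & Crystallographic groups, with torsion allowed
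\end{tabular}
\end{center}
Holomorphic automorphisms of flat K\"ahler manifolds are studied in \cite{HL}. As far as we know, no flat K\"ahler manifold with trivial $\Out(\pi_1X)$ has been described, nor any flat manifold with trivial $\Out(\pi_1X)$ and holonomy of odd order.

Rigidity makes symmetries hard to remove, for two reasons. First, it forces $T$ to have complex multiplication, and the resulting roots of unity tend to descend to $X$. Second, the translations of $T$ that commute with $G$ always descend. If $G$ is a $p$-group, as it is for all the rigid fourfolds of \cite{DG}, these translations form a nontrivial normal $p$-subgroup of $\Aut(X)$.

The holonomy groups we use have order $3^a7^b$. We make their actions free by standard devices: translation by a point fixed by complex multiplication, as in \cite{BC}, and induction from a subgroup, as in the cohomological proof of the Auslander-Kuranishi theorem \cite{AK,Ch}. We encode the desired automorphism group by a colored Cayley graph, as in \cite{Fr}. The main step is to glue the resulting lattices to a very large root lattice of type $A$. The gluing does not affect freeness, but it turns every symmetry into a signed permutation, and so it removes the complex multiplications.

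Given any finite group $K$, we will construct flat Calabi-Yau manifolds $X$ of arbitrarily large dimension, with holonomy of odd order, such that
\[
H^1(X,T_X)=0 \qquad\mbox{and}\qquad \Aut(X)\cong \Out(\pi_1X)\cong K .
\]
This is Theorem~\ref{main}. Thus every finite group is an answer to Problem 6 even when the manifold is required to be K\"ahler, or to have holonomy of odd order. For $K=1$ we obtain projective manifolds with trivial canonical bundle on which no nontrivial finite group acts effectively by homeomorphisms. All of our manifolds have infinite fundamental group; we prove nothing about simply connected Calabi-Yau manifolds.

\section{The manifolds}

\subsection{Notation and terminology}
\begin{eqnarray*}
K &:=& \mbox{the given finite group}\\
F &:=& \mbox{the field with } 3^6=729 \mbox{ elements}\\
\Tr,\ \tau &:=& \mbox{the traces } F\to\F_3 \mbox{ and } F\to \F_9\\
i &:=& \mbox{an element of } \F_9 \mbox{ with } i^2=-1\\
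\zeta &:=& \mbox{an element of order 7 in } F^*, \mbox{ so that } F=\F_3[\zeta]\\
\sigma &:=& \mbox{the automorphism } x\mapsto x^9 \mbox{ of } F. \mbox{ It has order 3, and } \sigma(\zeta)=\zeta^2.\\
B_0 &:=& \langle\zeta\rangle\rtimes\langle\sigma\rangle, \mbox{ a group of order 21 acting on } F\\
B &:=& F\rtimes B_0, \mbox{ where } (w,h) \mbox{ acts on } F \mbox{ by } x\mapsto h(x)+w\\
N &:=& F\rtimes\langle\zeta\rangle\subset B. \mbox{ Its abelianization is } \Z/7, \mbox{ on which } \sigma \mbox{ acts by } 2.\\
\omega &:=& \mbox{a primitive cube root of unity in } \C
\end{eqnarray*}

For $c\in\F_p$ we regard $c/p$ as an element of $\R/\Z$. A permutation $g$ of a set acts on functions by $(gf)(x)=f(g^{-1}x)$. If $L$ is a module over a group $D$, then $[D,L]$ is the subgroup generated by the elements $(g-1)l$, and $L_D=L/[D,L]$ is the group of coinvariants. Since $(gg'-1)-(g-1)-(g'-1)=(g-1)(g'-1)$, the rule $g\otimes l\mapsto (g-1)l$ defines a surjection
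\begin{equation}\label{coinv}
D^{ab}\otimes L_D\longrightarrow [D,L]_D .
\end{equation}
It is equivariant for any larger group that acts on $L$ and contains $D$ as a normal subgroup.

\subsection{More details: lattices, cocycles and affine maps}\label{details}

Let $G$ be a finite group acting faithfully on a lattice $M$, and put $T=\Hom(M,\R/\Z)$. By a \emph{cocycle} we mean a map $\alpha:G\times M\to\R/\Z$ that is additive in the second variable and satisfies
\[
\alpha(gg',m)=\alpha(g,g'm)+\alpha(g',m).
\]
It defines a right action of $G$ on $T$ by the affine maps
\[
R_g(z)(m)=z(gm)+\alpha(g,m).
\]
If $gm=m$, then $R_g(z)(m)-z(m)=\alpha(g,m)$ for all $z$. Hence
\begin{equation}\label{free}
R_g \mbox{ has no fixed point if } gm=m \mbox{ and } \alpha(g,m)\neq0 \mbox{ for some } m\in M.
\end{equation}

An affine automorphism of $T$ has the form $\phi(z)(m)=z(nm)+z_0(m)$, with $n\in GL(M)$ and $z_0\in T$. We call $n$ its linear part. Let $\cN\subset GL(M)$ be the group of linear parts of those $\phi$ that normalize the action of $G$. It contains $G$ as a normal subgroup.

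\begin{lem}\label{inv}
If $n\in\cN$, $g\in G$ and $gm=m$, then $\alpha(ngn^{-1},nm)=\alpha(g,m)$.
\end{lem}
\begin{proof}
Write $R_g\circ\phi=\phi\circ R_{g'}$. Comparing linear parts gives $g'=ngn^{-1}$. Now apply both sides to $z=0$ and evaluate at $m$.
\end{proof}

\begin{lem}\label{bieb}
Suppose that $G$ acts freely on $T$ and that $M_G=0$. Then $X=T/G$ is a flat manifold with holonomy $G$, the group $\Gamma=\pi_1X$ has trivial center, and
\[
\Out(\Gamma)\cong\Aff(X)\cong\cN/G,
\]
where $\Aff(X)$ is the group of affine diffeomorphisms of $X$.
\end{lem}
\begin{proof}
The group $\Gamma$ acts affinely on $\Hom(M,\R)$, with translation subgroup $\Hom(M,\Z)$. By Bieberbach's second theorem \cite{Ch}, every automorphism of $\Gamma$ is conjugation by an affine map. An affine map centralizing $\Gamma$ is a translation by an element of $\Hom(M_G,\R)=0$. So $\Gamma$ has trivial center, and $\Aut(\Gamma)$ is the normalizer of $\Gamma$ in the affine group. Therefore $\Out(\Gamma)=\Aff(X)$, and this is the quotient by $G$ of the normalizer of $G$ in $\Aff(T)$.

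An element of the latter normalizer with trivial linear part commutes with $G$, because $G$ is faithful on $M$. It is then a translation by an element of $\Hom(M_G,\R/\Z)=0$. So elements of the normalizer are determined by their linear parts.
\end{proof}

\subsection{The plan}
We first build a $B$-lattice $J$ with no coinvariants, carrying a cocycle that detects all elements of order $3$. We then define a group $G$ with many maps onto $B$, and glue the pullbacks of $J$ to root lattices to obtain $M$ and $\alpha$. Next we prove that $\cN=G\rtimes K$. Finally we put a $K$-invariant complex structure on $T/G$.

\section{Construction of the free action}

\subsection{The basic block}\label{block}

Let $\cF$ and $\cU$ be the spaces of $\Q$-valued functions with sum zero on $F$ and on $\F_7$ respectively. The group $B$ acts on $\cF$. It acts on $\F_7$, and hence on $\cU$, as follows: translations act trivially, $\zeta$ acts by $\ell\mapsto \ell+1$, and $\sigma$ acts by $\ell\mapsto2\ell$.

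For $y\in F^*$ and $j\in\F_3$, consider the affine hyperplane $\Pi_{y,j}=\{x: \Tr(yx)=j\}$ and the function
\[
d_{y,j}=\mathbf{1}_{\Pi_{y,j}}-\tfrac13\ \in\ \cF .
\]
We have $d_{-y,-j}=d_{y,j}$ and $\sum_j d_{y,j}=0$. The three $d_{y,j}$ generate a lattice $L_y=L_{-y}$ of rank two, whose complexification is spanned by the characters $\omega^{\pm\Tr(yx)}$. So $\cF$ is the direct sum of the spaces $L_y\otimes\Q$, taken over the pairs $\pm y$. Let $h\mapsto h^*$ be the action of $B_0$ on $F$ given by $\zeta^*y=\zeta^{-1}y$ and $\sigma^*y=\sigma(y)$. It is $\F_9$-linear and satisfies $\Tr(h^*y\cdot h(x))=\Tr(yx)$. Therefore
\[
(w,h)\,d_{y,j}=d_{h^*y,\ j+\Tr(h^*y\cdot w)} .
\]

The lattice $J$ has two summands. For the first, choose a $B_0$-stable subset $Y$ of $F^*\setminus\pm\langle\zeta\rangle$ containing exactly one element of each pair $\pm y$. This is possible because the orbits have odd size, so none is stable under $-1$. For $y\notin\pm\langle\zeta\rangle$, let $\nu(y)$ be the sign such that $\nu(y)y\in Y$. Put
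\[
L=\bigoplus_{y\in Y}L_y,\qquad J_1=[N,L].
\]
Thus $J_1$ is generated by the differences $d_{y,j}-d_{y',j'}$ with $y\in Y$ and $y'\in\langle\zeta\rangle y$.

For the second summand, let $\Omega$ be the set of $21$ hyperplanes $[\ell,j]:=\Pi_{\zeta^{-\ell},j}$, with $\ell\in\F_7$ and $j\in\F_3$. It is stable under $B$, and $N$ is transitive on it. There is an equivariant map
\[
\Z[\Omega]\to\cF\oplus\Q^{\F_7},\qquad [\ell,j]\mapsto (d_{\zeta^{-\ell},j},\ \mathbf 1_{\ell}).
\]
If the first component of the image of $m$ vanishes, then the coefficients of $m$ do not depend on $j$, and the second component is three times this family of coefficients. In particular the map is injective, and we treat it as an inclusion. For an element $m$ with integer valued second component $u$, put
\[
\mu_1(m)=\sum_{\ell}\ell\,u(\ell)\in\F_7,\qquad \mu_2(m)=\sum_\ell \ell^2u(\ell)\in\F_7 .
\]
Let $J_2\subset\Z[\Omega]$ consist of the elements of degree zero with $\mu_1=0$, and set
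\[
J=J_1\oplus J_2\ \subset\ \cF\oplus\cU .
\]
On $J$ the function $\mu_2$ is $N$-invariant, and $\mu_2(\sigma m)=4\mu_2(m)$. Finally, let $P\subset\cF$ be the lattice of functions whose values are all congruent to one another modulo $\Z$.

\begin{prop}\label{J}
The lattice $J$ is $B$-stable and has the following properties.
\begin{enumerate}
\item $J_B=0$.
\item If $(f,u)\in J$, then $f$ is integer valued. If moreover $f\in J_1\otimes\Q$, then all values of $u$ are divisible by $3$.
\item $3^6P\subset J$.
\end{enumerate}
\end{prop}
\begin{proof}
The group $L_N$ is killed by $3$, and $N^{ab}=\Z/7$. So $(J_1)_N=0$ by \eqref{coinv}. Let $Z=[N,\Z[\Omega]]$ be the lattice of elements of degree zero. By \eqref{coinv}, $Z_N$ is a quotient of $\Z/7$, so $\mu_1$ induces an isomorphism $Z_N\cong\Z/7$, and $\sigma$ acts on it by $2$. Hence $J_2=[N,Z]$, and this is $B$-stable. By \eqref{coinv} again, $(J_2)_N$ is a quotient of $\Z/7$ on which $\sigma$ acts by $4$. So $(J_2)_B=0$, which proves (1).

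The first components of elements of $J$ are sums of differences of indicator functions, so they are integer valued. If $f\in J_1\otimes\Q$, then the $J_2$-part of $(f,u)$ is $(0,u)$, and we observed above that such a $u$ is divisible by $3$. This proves (2).

The lattice $P$ is generated by the functions $\mathbf 1_x-3^{-6}$. There are $364$ affine hyperplanes through $x$, and $121$ of them pass through any given second point. Therefore
\[
\sum_{\pm y}d_{y,\Tr(yx)}=3^5(\mathbf 1_x-3^{-6}).
\]
For every $y\in F^*$ we have $3d_{y,j}=(d_{y,j}-d_{y,j+1})+(d_{y,j}-d_{y,j+2})\in J$. This proves (3).
\end{proof}

We now define a cocycle $\beta:B\times J\to\frac13\Z/\Z$. On $L$, put
\[
\beta((w,h),d_{y,j})=\tfrac13\Tr(i\cdot h^*y\cdot w)\qquad (y\in Y).
\]
This respects the relations $\sum_jd_{y,j}=0$. The cocycle identity follows from $(w,h)(w',h')=(w+h(w'),hh')$ and $\Tr(i\cdot h^*y\cdot h(x))=\Tr(iyx)$. For a translation $w$ and any $y\notin\pm\langle\zeta\rangle$ we get
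\begin{equation}\label{beta}
\beta(w,d_{y,j})=\tfrac13\nu(y)\Tr(iyw).
\end{equation}

On $\Z[\Omega]$ we use an induced cocycle. Since $\tau(1)=0$, the additive form of Hilbert's Theorem 90 gives $\eta\in F$ with $\sigma^{-1}(\eta)=\eta+1$. Then
\begin{equation}\label{eta}
\Tr(\eta\,\sigma(w))=\Tr(\eta w)+\Tr(w).
\end{equation}
The stabilizer of $[0,0]$ in $B$ is $\ker(\Tr)\rtimes\langle\sigma\rangle$. By \eqref{eta}, the formula $\varphi(w,\sigma^p)=\Tr(\eta w)$ defines a homomorphism from this stabilizer to $\F_3$. For each $o\in\Omega$ choose $b_o\in B$ with $b_o[0,0]=o$. We take $b_{[0,0]}=1$, and we take $b_{[0,1]}$ to be translation by an element $w_1$ of trace $1$. Put
\[
\beta(b,o)=\tfrac13\varphi(b_{bo}^{-1}\,b\,b_o).
\]
This is a cocycle because $\varphi$ is a homomorphism. Restricting the two cocycles to $J_1$ and $J_2$ defines $\beta$ on $J$.

\begin{prop}\label{detect}
For $w\in F$ and $y\in F^*\setminus\pm\langle\zeta\rangle$, consider the conditions
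\begin{equation}\label{pair}
\tau(yw)=0,\qquad \tau(\zeta yw)=i .
\end{equation}
\begin{enumerate}
\item For every $y$ there is a solution $w$, and for every $w\neq0$ there is a solution $y$.
\item If \eqref{pair} holds, then translation by $w$ fixes $m_y:=d_{\zeta y,0}-d_{y,0}\in J_1$, and $\beta(w,m_y)=\frac13\nu(y)$.
\item The element $\sigma$ fixes $m=[0,1]-[0,0]\in J_2$, and $\beta(\sigma,m)=\frac13$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\zeta\notin\F_9$, the forms $\tau(x)$ and $\tau(\zeta x)$ are independent over $\F_9$. So there are nine possible values of the product $yw$. They are nonzero, and no two are opposite. The set $\pm\langle\zeta\rangle$ consists of only seven opposite pairs, so (1) follows.

The trace from $\F_9$ to $\F_3$ sends $i$ to $0$ and $i^2$ to $1$. So \eqref{pair} gives
\[
\Tr(yw)=\Tr(\zeta yw)=\Tr(iyw)=0,\qquad \Tr(i\zeta yw)=1,
\]
and (2) follows from \eqref{beta}. For (3), we have $\beta(\sigma,[0,0])=0$, while $\beta(\sigma,[0,1])=\frac13\varphi(\sigma(w_1)-w_1,\sigma)=\frac13$ by \eqref{eta}.
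\end{proof}

\subsection{The holonomy group}

Choose a nonempty finite set $S$ on which $K$ acts freely. Let $A$ be the $\F_7$-vector space with coordinates $p_s,q_s$ $(s\in S)$, on which $K$ acts by permuting the indices. Let $\Lambda$ be the following set of pairwise non-proportional linear forms on $A$. To each $\lambda\in\Lambda$ we attach a second form $t_\lambda$, linearly independent of $\lambda$.
\begin{center}
\begin{tabular}{l|c}
$\lambda$ & $t_\lambda$\\ \hline
$q_s$ & $p_s$\\
$p_s+cq_s\quad (c\in\F_7)$ & $q_s$\\
$p_s+q_{s'}\quad (s'\ne s)$ & $q_{s'}$
\end{tabular}
\end{center}
The group $K$ acts freely on $\Lambda$, and $\lambda\mapsto t_\lambda$ is equivariant.

\begin{lem}\label{forms}
\begin{enumerate}
\item For every nonzero $a\in A$ there is a $\lambda\in\Lambda$ with $\lambda(a)=0$ and $t_\lambda(a)\neq0$.
\item Suppose that $\theta\in GL(A)$ takes each $\ker\lambda$, $\lambda\in\Lambda$, to the kernel of a form in the orbit $K\lambda$. Then $\theta$ is a scalar times an element of $K$.
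\end{enumerate}
\end{lem}
\begin{proof}
If some $q_s(a)$ is nonzero, take $\lambda=p_s+cq_s$ for the appropriate $c$. Otherwise some $p_s(a)$ is nonzero, and we take $\lambda=q_s$. This proves (1).

In (2), the induced map on linear forms sends each $p_s$ to a multiple of $p_{k(s)s}$ and each $q_{s'}$ to a multiple of $q_{k'(s')s'}$, for unique $k(s),k'(s')\in K$. For all $s,s'$, equal or not, it also sends $p_s+q_{s'}$ to a multiple of $p_{ks}+q_{ks'}$ for some $k\in K$. So $k(s)=k'(s')$, and the two multipliers agree. As $s$ and $s'$ are arbitrary, the claim follows.
\end{proof}

Let $V=\bigoplus_{\lambda\in\Lambda}F_\lambda$ be a sum of copies of $F$. We let $a\in A$ act on $F_\lambda$ as multiplication by $\zeta^{\lambda(a)}$, and we let $\sigma$ act on all summands simultaneously. Then $\sigma a\sigma^{-1}=2a$. Our holonomy group is
\[
G=V\rtimes(A\rtimes\langle\sigma\rangle),\qquad |G|=3^{6|\Lambda|+1}\cdot7^{2|S|}.
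\]
It acts on the set $V$ by affine maps, and its action on the coordinate $F_\lambda$ defines a surjection $\rho_\lambda:G\to B$. The group $K$ acts on $G$ by automorphisms: it permutes the $F_\lambda$, acts on $A$ as above, and fixes $\sigma$.

Regard $J$ as a $G$-module through $\rho_\lambda$. For $g=va\sigma^p$, with $v\in V$ and $a\in A$, put
\begin{equation}\label{alphal}
\alpha_\lambda(g,m)=\beta(\rho_\lambda(g),m)+\tfrac17\,4^p\,t_\lambda(a)\,\mu_2(m).
\end{equation}
The second term is a cocycle, because $(a\sigma^p)(a'\sigma^{p'})=(a+2^pa')\sigma^{p+p'}$, $\mu_2(gm)=4^p\mu_2(m)$, and $2\cdot4=1$ in $\F_7$. So $\alpha_\lambda$ is a cocycle.

\subsection{Gluing}

Let $r\geq8$ be the number of $K$-orbits in $\Lambda$. Label the orbits by the distinct integers $7,8,\dots,r+6$, and let $e_\lambda$ be the label of the orbit of $\lambda$. Choose a set $\Lambda_1$ of orbit representatives. For $k\in K$ put
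\[
\Lambda_k=k\Lambda_1,\qquad V_k=\bigoplus_{\lambda\in\Lambda_k}F_\lambda .
\]
Thus $V=\bigoplus_kV_k$, and $G$ acts on each set $V_k$. Let $\cE_k$ be the space of $\Q$-valued functions on $V_k$ with sum zero, with the quadratic form $\|f\|^2=\sum_xf(x)^2$. The integer valued functions form a root lattice $I_k\subset\cE_k$ of type $A_{3^{6r}-1}$. For each $\lambda$, let $\cU_\lambda$ be a copy of $\cU$, with $G$ acting through $\rho_\lambda$. For $\lambda\in\Lambda_k$ define
\[
\iota_\lambda:\cF\oplus\cU\to\cE_k\oplus\cU_\lambda,\qquad (f,u)\mapsto(3^{-e_\lambda}f\circ\mathrm{pr}_\lambda,\ u),
\]
where $\mathrm{pr}_\lambda:V_k\to F_\lambda$ is the projection. The images of the $\iota_\lambda$ are linearly independent, since they involve functions of mean zero in different variables. Our lattice is
\[
M=\bigoplus_{k\in K}M_k,\qquad M_k=I_k+\sum_{\lambda\in\Lambda_k}\iota_\lambda(J)\ \subset\ \cE_k\oplus\bigoplus_{\lambda\in\Lambda_k}\cU_\lambda .
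\]
The group $G\rtimes K$ acts faithfully on $M$. Here $G$ preserves each $M_k$, while $K$ permutes them simply transitively.

\begin{lem}\label{glue}
\begin{enumerate}
\item If $\sum_{\lambda\in\Lambda_k}\iota_\lambda(m_\lambda)\in I_k$ with $m_\lambda\in\cF\oplus\cU$, then each $m_\lambda$ lies in $\cF\cap3J$.
\item $M\cap\iota_\lambda(\cF\oplus\cU)=\iota_\lambda(J)$.
\item There is a unique cocycle $\alpha:G\times M\to\R/\Z$ that vanishes on every $I_k$ and satisfies $\alpha(g,\iota_\lambda m)=\alpha_\lambda(g,m)$ for all $\lambda$ and all $m\in J$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the $\cU$-components clearly vanish. Varying one coordinate of $V_k$ at a time shows that $3^{-e_\lambda}m_\lambda\in P$. Since $e_\lambda\geq7$, Proposition~\ref{J}(3) gives $m_\lambda\in3J$.

If $\iota_\lambda(m)\in M$, then it differs from an element of $I_k$ by an element $\sum_{\lambda'}\iota_{\lambda'}(m_{\lambda'})$ with all $m_{\lambda'}\in J$. By (1), $m-m_\lambda\in J$. This proves (2).

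The first term of \eqref{alphal} vanishes on $3J$, and the second vanishes on $\cF\cap J$. So by (1), the cocycle $\bigoplus\alpha_\lambda$ on $\bigoplus_{\lambda\in\Lambda_k}\iota_\lambda(J)$ vanishes on the intersection of this lattice with $I_k$. It therefore extends by zero on $I_k$, which proves (3).
\end{proof}

From now on $G$ acts on $T=\Hom(M,\R/\Z)$ by means of $\alpha$, as in Section~\ref{details}.

\begin{prop}\label{isfree}
The action of $G$ on $T$ is free, $M_G=0$, and $G\rtimes K\subset\cN$.
\end{prop}
\begin{proof}
It suffices to check freeness on one generator of each subgroup of prime order, up to conjugacy. By Sylow's theorem we may assume that it lies in $A$ or in $V\rtimes\langle\sigma\rangle$. An element $v\sigma$ of order $3$ satisfies $v+\sigma(v)+\sigma^2(v)=0$, so it is conjugate to $\sigma$ by Hilbert's Theorem 90. This leaves three cases, and in each we apply \eqref{free}.

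For $\sigma$ we use Proposition~\ref{detect}(3) in any $\iota_\lambda(J)$. For a nonzero $v\in V$ we choose $\lambda$ with $v_\lambda\neq0$, and use Proposition~\ref{detect}(1),(2) in $\iota_\lambda(J)$. For a nonzero $a\in A$ we choose $\lambda$ as in Lemma~\ref{forms}(1). Then $\rho_\lambda(a)=1$. The element
\begin{equation}\label{mstar}
m_*=[0,0]-2[1,0]+[2,0]\in J_2
\end{equation}
has $\mu_2(m_*)=2$, so $\alpha_\lambda(a,m_*)=\frac27t_\lambda(a)\neq0$.

By \eqref{coinv}, $(I_k)_V$ is an equivariant quotient of $V$, and $V_A=0$. So $(I_k)_G=0$. Together with Proposition~\ref{J}(1), this shows that $M$ is a sum of submodules with no coinvariants. Hence $M_G=0$.

Finally, $\alpha(kgk^{-1},km)=\alpha(g,m)$ for all $k\in K$, $g\in G$ and $m\in M$, because all the data are $K$-equivariant. So the map $z\mapsto z\circ k$ of $T$ normalizes the action of $G$.
\end{proof}

\section{Affine automorphisms of $T/G$}

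Our objective in this section is the reverse inclusion $\cN\subset G\rtimes K$. We begin by recovering the root lattices from the $G$-module $M$. Put $\cE=\bigoplus_k\cE_k$, an orthogonal sum, and let $M'=\bigoplus_kM'_k$ be the projection of $M$ to $\cE$. For $f=(f_k)\in\cE$ and a nontrivial character $\chi$ of some $V_k$, put $\hat f(\chi)=\sum_{x\in V_k}f_k(x)\chi(x)$.

\begin{lem}\label{roots}
\begin{enumerate}
\item For each $\chi$, the image of $M'$ under $f\mapsto\hat f(\chi)$ is the ideal $(1-\omega)\Z[\omega]$.
\item The vectors $f\in M'$ with $\|f\|^2=2$ are exactly the roots of the lattices $I_k$.
\end{enumerate}
\end{lem}
\begin{proof}
The image of $I_k$ is generated by the differences of cube roots of unity, so it is $(1-\omega)\Z[\omega]$. The remaining generators of $M'_k$ have the form $3^{-e_\lambda}f\circ\mathrm{pr}_\lambda$ with $f$ integer valued. Their Fourier coefficients lie in $3^{6(r-1)-e_\lambda}\Z[\omega]$, and $6(r-1)-e_\lambda\geq5r-12>0$. This proves (1).

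Let $f\in M'_k\setminus I_k$. Its values lie in $3^{-r-6}\Z$, and modulo $\Z$ it is a sum of functions of one coordinate each. If all of these are constant modulo $\Z$, then no value of $f$ is an integer. If the one belonging to $\lambda$ is not constant modulo $\Z$, then $f$ takes a non-integral value on each of the $3^{6(r-1)}$ cosets of $F_\lambda$. In both cases
\[
\|f\|^2\geq3^{6(r-1)}\cdot3^{-2(r+6)}=3^{4r-18}>2 .
\]
This proves (2).
\end{proof}

\begin{lem}\label{perm}
Let $n\in\cN$. Then $n$ preserves $\cE$ and $\bigoplus_\lambda\cU_\lambda$. There are signs $\epsilon_k$, and a permutation $\pi$ of the disjoint union $\coprod_kV_k$ that permutes the subsets $V_k$, such that $nf=\epsilon_k\,\pi f$ for all $f\in\cE_k$.
\end{lem}
\begin{proof}
The subgroup $V$ is the largest normal $3$-subgroup of $G$, so $n$ normalizes it. Hence $n$ preserves the space $\bigoplus\cU_\lambda$ of $V$-invariants and its unique $V$-stable complement $\cE$. It therefore preserves $M'$.

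Each character of $V$ occurs at most once in $\cE\otimes\C$, and the forms $f\mapsto \hat f(\chi)$ span the eigenlines of $V$ in the dual space. So there are a permutation $\chi\mapsto\chi'$ and constants $c_\chi$ such that $\widehat{nf}(\chi')=c_\chi\hat f(\chi)$ for all $f$. By Lemma~\ref{roots}(1), each $c_\chi$ is a unit of $\Z[\omega]$, so $|c_\chi|=1$. By Parseval's identity, $n$ is an isometry of $\cE$.

By Lemma~\ref{roots}(2), $n$ preserves the root system of $\bigoplus I_k$, and so permutes its irreducible components. Every automorphism of a root system of type $A$ is, up to sign, a permutation of the coordinates.
\end{proof}

For $c=\pm1$, let $\kappa_c$ be the automorphism of $F$ given by $\kappa_1(x)=x$ and $\kappa_{-1}(x)=x^{27}$. It commutes with $\sigma$, its square is the identity, and
\[
\kappa_c(\zeta)=\zeta^c,\qquad \kappa_c(i)=ci .
\]
Let $c_*$ be the automorphism of $\cU$ induced by $\ell\mapsto c\ell$.

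\begin{lem}\label{normal}
Every element of $\cN$ can be multiplied by an element of $G\rtimes K$ to give an element $n$ of the following form. There is a sign $c$ such that conjugation by $n$ fixes $\sigma$, acts on $A$ by $c$, and acts on each $F_\lambda$ by
\[
\pi_\lambda(x)=\xi_\lambda\kappa_c(x),\qquad \xi_\lambda\in\F_9^* .
\]
The permutation $\pi$ of Lemma~\ref{perm} is $\bigoplus_{\lambda\in\Lambda_k}\pi_\lambda$ on each $V_k$. Moreover $n$ acts on each $\cU_\lambda$ as $\delta_\lambda c_*$, with $\delta_\lambda=\pm1$.
\end{lem}
\begin{proof}
Let $\theta$ be the automorphism $g\mapsto ngn^{-1}$ of $G$. By Lemma~\ref{perm}, $\theta(g)=\pi g\pi^{-1}$ as permutations of $\coprod V_k$. After multiplying $n$ by an element of $V$, we may assume that $\pi$ permutes the origins of the $V_k$. Applying $\theta(v)\pi=\pi v$ to these origins shows that $\pi$ agrees with $\theta$ on each $V_k\subset V$. Also $\theta$ preserves the common stabilizer $A\rtimes\langle\sigma\rangle$ of the origins, and hence preserves $A$. After multiplying $n$ by an element of $A$, we may assume by Sylow's theorem that $\theta$ preserves $\langle\sigma\rangle$.

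The $F_\lambda$ are simple $A$-modules with distinct kernels $\ker\lambda$, so $\theta$ permutes them. Suppose that $\theta(F_\lambda)=F_{\lambda'}$. Then $\theta(\ker\lambda)=\ker\lambda'$, and $n$ carries $M\cap\iota_\lambda(\cF)$ onto $M\cap\iota_{\lambda'}(\cF)$. By Lemma~\ref{glue}(2) and Proposition~\ref{J}(2), the functions in $M\cap\iota_\lambda(\cF)$ take values in $3^{-e_\lambda}\Z$, and $\iota_\lambda(m_y)$ takes the value $3^{-e_\lambda}$. A signed permutation preserves the group generated by the values of a function. So $e_\lambda=e_{\lambda'}$, that is, $\lambda'\in K\lambda$.

By Lemma~\ref{forms}(2), we may multiply $n$ by an element of $K$ so that $\theta$ acts on $A$ by a scalar $c$. After multiplying by a power of $\sigma$ we have $c=\pm1$. These changes keep the earlier normalizations. Now $\theta(\sigma)$ acts on $A$ by $2$, so $\theta(\sigma)=\sigma$, and $\theta$ preserves each $F_\lambda$. Let $\pi_\lambda$ be its restriction to $F_\lambda$. The additive map $\pi_\lambda\kappa_c$ commutes with $\zeta$, so it is multiplication by an element $\xi_\lambda$ of $F=\F_3[\zeta]$. It also commutes with $\sigma$, so $\xi_\lambda\in\F_9^*$.

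Finally, $n$ preserves $\cU_\lambda$, which is the space of invariants of $V\rtimes\ker\lambda$. On it, $nc_*^{-1}$ commutes with $G$. The commutant of $A$ on $\cU_\lambda$ is the seventh cyclotomic field, and the commutant of $G$ is its subfield $\Q(\sqrt{-7})$. Both $n$ and $c_*$ preserve the projection of $M$ to $\cU_\lambda$. So $nc_*^{-1}$ is a unit in the ring of integers of $\Q(\sqrt{-7})$, hence is $\pm1$.
\end{proof}

\begin{thm}\label{normalizer}
We have $\cN=G\rtimes K$.
\end{thm}
\begin{proof}
Let $n$ be as in Lemma~\ref{normal}. We must show that $n=1$. Fix $k\in K$ and $\lambda\in\Lambda_k$, and write $\epsilon,\delta,\xi,\kappa$ for $\epsilon_k,\delta_\lambda,\xi_\lambda,\kappa_c$. By Lemma~\ref{glue}(2), $n$ preserves $\iota_\lambda(J)$. We identify this lattice with $J$. Then
\[
n(f,u)=(\epsilon\,\pi_\lambda f,\ \delta\,c_*u),\qquad \pi_\lambda d_{y,0}=d_{\xi^{-1}\kappa(y),0} .
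\]

We first use the lattice $J$. Let $m_*=(f_*,u_*)$ be the element \eqref{mstar}, and note that $u_*(0)=1$. If $\xi\neq\pm1$, then $\xi^{-1}\langle\zeta\rangle$ is disjoint from $\pm\langle\zeta\rangle$, so $\pi_\lambda f_*\in J_1\otimes\Q$. This contradicts Proposition~\ref{J}(2), applied to $nm_*$. So $\xi=\pm1$. It follows that $(\pi_\lambda f_*,c_*u_*)$ is the element
\[
m'=[0,0]-2[c,0]+[2c,0]\in J_2 .
\]
Then $nm_*-\epsilon m'=(0,(\delta-\epsilon)c_*u_*)$ lies in $J$. By Proposition~\ref{J}(2), $3$ divides $\delta-\epsilon$. Hence $\delta=\epsilon$ and $nm_*=\epsilon m'$.

Next we use the $7$-part of the cocycle. Choose $a\in\ker\lambda$ with $t_\lambda(a)\neq0$. It fixes $m_*$, and $\mu_2(m')=\mu_2(m_*)=2$. Lemma~\ref{inv} gives
\[
\tfrac27\,t_\lambda(a)=\alpha_\lambda(a,m_*)=\alpha_\lambda(ca,\epsilon m')=\tfrac27\,\epsilon c\,t_\lambda(a).
\]
So $\epsilon=c$.

Lastly we use the $3$-part. Let $y\in F^*\setminus\pm\langle\zeta\rangle$, and choose $w\in F_\lambda$ satisfying \eqref{pair}. Put $y'=\xi\kappa(y)$, which also lies outside $\pm\langle\zeta\rangle$. Then
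\[
nm_y=\epsilon\,(d_{\zeta^cy',0}-d_{y',0})\in J_1 .
\]
We have $\xi^2=1$ and $\Tr(i\kappa(x))=c\Tr(ix)$. So \eqref{beta} gives
\[
\beta(\pi_\lambda w,nm_y)=\tfrac13\,\epsilon\,\nu(y')\big(\Tr(i\kappa(\zeta yw))-\Tr(i\kappa(yw))\big)=\tfrac13\,\epsilon c\,\nu(y')=\tfrac13\nu(y').
\]
By Lemma~\ref{inv} and Proposition~\ref{detect}(2), this equals $\frac13\nu(y)$. Therefore
\[
\nu(\xi\kappa(y))=\nu(y)\qquad\mbox{for all } y\in F^*\setminus\pm\langle\zeta\rangle .
\]
Recall that $\nu(-y)=-\nu(y)$. Take $y_0\in\F_{27}$ of order $13$. Neither $y_0$ nor $iy_0$ lies in $\pm\langle\zeta\rangle$. Since $\kappa(y_0)=y_0$, we get $\xi=1$. Since $\kappa(iy_0)=c\,iy_0$, we then get $c=1$.

So $c$ and all the $\epsilon_k$, $\delta_\lambda$ and $\xi_\lambda$ are equal to $1$, and $n=1$.
\end{proof}

\begin{cor}\label{real}
The flat manifold $X=T/G$ has holonomy group $G$, of odd order. Its fundamental group has trivial center, and $\Out(\pi_1X)\cong\Aff(X)\cong K$.
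\end{cor}
\begin{proof}
Combine Lemma~\ref{bieb}, Proposition~\ref{isfree} and Theorem~\ref{normalizer}.
\end{proof}

\section{Complex structures and holomorphic automorphisms}

We identify $M\otimes\C$ with the space of translation invariant complex $1$-forms on $T$. A complex structure on the torus $T$ is then a decomposition $M\otimes\C=W\oplus\overline W$, where $W$ is the space of forms of type $(1,0)$.

\begin{lem}\label{type}
There is such a decomposition for which $W$ is stable under $G\rtimes K$, the group $G$ acts trivially on $\det W$, and $\Hom_G(W,\overline W)=0$.
\end{lem}
\begin{proof}
The space $M\otimes\C$ has a basis consisting of the nontrivial characters of the groups $V_k$, together with the nontrivial characters of $\F_7$ in each $\cU_\lambda$. The former are eigenvectors for distinct nontrivial characters of $V$. The latter are fixed by $V$, and are eigenvectors for distinct nontrivial characters of $A$. So $M\otimes\C$ is a multiplicity free representation of $G$ with no trivial constituent, and every subrepresentation is spanned by a subset of this basis.

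By Burnside's theorem, a group of odd order has no nontrivial self-conjugate irreducible representation. So the constituents of $M_1\otimes\C$ fall into conjugate pairs. Let $W_1$ be the sum of one constituent from each pair, and put $W=\bigoplus_kkW_1$. This is stable under $G\rtimes K$ and complementary to $\overline W$. Multiplicity freeness gives $\Hom_G(W,\overline W)=0$.

The abelianization of $G$ is generated by $\sigma$, which acts on a basis of $W$ by a permutation of odd order. So $G$ acts trivially on $\det W$.
\end{proof}

\begin{thm}\label{main}
For every finite group $K$ there are smooth complex projective varieties $X$, of arbitrarily large dimension, with the following properties.
\begin{enumerate}
\item $X$ is the quotient of an abelian variety by a free action of a group of order $3^a7^b$.
\item The canonical bundle of $X$ is trivial, and $h^{1,0}(X)=h^{2,0}(X)=0$.
\item $H^1(X,T_X)=0$.
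\item $\Aut(X)\cong K$, and the natural map $\Aut(X)\to\Out(\pi_1X)$ is an isomorphism.
\item $X$ is not isomorphic to its complex conjugate.
\end{enumerate}
\end{thm}
\begin{proof}
Give $T$ the complex structure of Lemma~\ref{type}. Then $G$ acts holomorphically, so $X=T/G$ is a compact flat K\"ahler manifold, and $K$ acts holomorphically on it. Its real dimension is $|K|(3^{6r}-1+6r)$, which grows with $|S|$.

A generator of $\det W$ descends to a nowhere vanishing holomorphic volume form on $X$. Since $W^*\cong\overline W$ as representations of $G$, we have
\[
H^{1,0}(X)=W^G=0,\qquad H^{2,0}(X)=(\wedge^2W)^G\subset\Hom_G(\overline W,W)=0,
\]
\[
H^1(X,T_X)=(W^*\otimes\overline W)^G=\Hom_G(W,\overline W)=0 .
\]
By Kodaira's embedding theorem, the vanishing of $h^{2,0}$ makes $X$ projective, and so its finite cover $T$ is projective too. This proves (1), (2) and (3).

A holomorphic or antiholomorphic automorphism of $X$ lifts to $T$, because the translation lattice is a characteristic subgroup of $\pi_1X$ \cite{Ch}. Such a map of a complex torus is affine. By Corollary~\ref{real}, the affine automorphisms of $X$ are exactly the elements of $K$, and these are holomorphic. This proves (4) and (5).
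\end{proof}

\begin{cor}
Let $X$ be as in Theorem~\ref{main}. Every finite group acting effectively on $X$ by homeomorphisms is isomorphic to a subgroup of $K$. In particular, there are flat Calabi-Yau manifolds that have no periodic homeomorphism other than the identity.
\end{cor}
\begin{proof}
A theorem of Borel \cite{CR} says that a finite group acting effectively on a closed aspherical manifold whose fundamental group has trivial center injects into $\Out(\pi_1)$. Apply this together with Corollary~\ref{real}.
\end{proof}

\begin{rem}
The smallest case of the construction is $K=1$, $|S|=1$, $r=8$. The holonomy group then has order $3^{49}\cdot7^2$, and $X$ has complex dimension $(3^{48}+47)/2$. Nearly all of this comes from the root lattice. We have not tried to make it small.
\end{rem}

\section{Open problems}

What is the least dimension of a flat K\"ahler manifold with trivial $\Out(\pi_1)$, and what is the smallest possible holonomy group of odd order? It cannot be a $p$-group, since then $M_G\neq0$.

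Theorem~\ref{main} controls $h^{p,0}$ only for $p\leq 2$ and, by Serre duality, for $p\geq \dim X-2$. Can every finite group still be realized if all the intermediate $h^{p,0}$ are required to vanish? Is every finite group the automorphism group of a rigid simply connected Calabi-Yau manifold? Our argument relies on Bieberbach's theorems and does not apply to the second question.

\end{document}
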